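\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\PP}{{\mathtt P}}
\newcommand{\EE}{{\mathtt E}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\LL}{{\mathcal L}}
\let\phi=\varphi
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{lmm}[theo]{Lemma}

\title{Drift, diffusion and the Einstein relation for a rod
in a dilute planar Maxwellian gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A vertical rod in the plane slides along the horizontal axis under a
constant force and collides elastically with the atoms of an ideal gas.
The gas is Maxwellian, with no cutoff on small vertical velocities, so the
time during which an atom can recollide has infinite mean. For any mass of
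the rod and any sufficiently small fixed density, we prove the law of large
numbers, a nondegenerate invariance principle, and the convergence of the
law of the velocity. The speed has the sign of the force and satisfies the
Einstein relation. The proof compares the motion with Markov processes of
finite memory, whose correctors are estimated by induction on the length
of the memory.
\\[.3cm]\textbf{Keywords:} Rayleigh gas, driven particle, recollisions,
Doeblin condition, martingale approximation, Einstein relation
\\[.3cm]\textbf{AMS subject classifications:} 60K35.
Secondary: 60F17, 82C05, 82C70
\end{abstract}

\section{Introduction}
\label{s_intro}

Mechanical models of Brownian motion describe a body that collides
elastically with the atoms of an ideal gas. The evolution is deterministic,
and only the initial condition is random. If a constant force acts on the
body, one expects its displacement to be a drift plus a diffusion, and the
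mobility to be proportional to the diffusivity. The obstacle to a proof is
memory: an atom that has been hit may be hit again, and the body leaves
behind a region from which atoms are missing. Memory disappears in the limit
of infinite mass ratio, where the velocity becomes an Ornstein--Uhlenbeck
process~\cite{H,DGL}. At fixed parameters it persists.
See~\cite{SS,ST} for bounds on the variance in the one-dimensional gas at
equilibrium, and~\cite{CMP} for the power-law relaxation that recollisions
cause in a mean-field model.

A standard model for the driven motion is a vertical rod in the plane,
constrained to move horizontally. Collisions do not change the vertical
velocities, so every atom eventually leaves the strip swept by the rod.

Let us recall what is known for this model. Calderoni and D\"urr~\cite{CD}
derived the Smoluchowski equation in a scaling limit, for a gas with four
velocities. At fixed parameters, Boldrighini and Soloveitchik proved
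convergence to a stationary state, drift and diffusion in~\cite{BS1}, and
the Einstein relation in~\cite{BS2}. Their gas is not Maxwellian: its
vertical velocities are bounded away from zero. The memory then has bounded
length, and the system seen from the rod is an exponentially ergodic Harris
chain. A related one-dimensional model, with atoms that are initially at
rest and have finite lifetimes, is studied in~\cite{PSV}. To our knowledge,
for the Maxwellian gas even the existence of the speed under a nonzero force
has not been proved at any positive density.

The cutoff changes the nature of the problem. In a Maxwellian gas, an atom
that hits the rod stays in the strip for a further time~$s$ with probability
of order~$1/s$. Thus, at time~$t$, the strip contains on average of
order~$\log t$ atoms that have already collided, however small the density
is. One cannot obtain a regenerative structure by waiting for them to leave.

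In this paper we prove the law of large numbers, the invariance principle
and the Einstein relation for the Maxwellian gas. The mass of the rod is
arbitrary, and so is the ratio of the force to the pressure force on one
face of the rod. We assume that the gas is dilute, in the sense that the rod
is short compared with the distance between atoms. The density is kept fixed
as time tends to infinity. We do not know how to remove this assumption, and
the case of a dense Maxwellian gas remains open.

The strategy is to cut the memory at length~$R$, to regenerate the truncated
process, and to control the result as $R\to\infty$. Comets and
Popov~\cite{CP} used truncation and regeneration in this way for random walks
in random environment with unbounded jumps, where an integrable tail makes
the regeneration probability uniform in the truncation. Here the tail is not
integrable, and our lower bound on that probability is a small negative
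power of~$R$. We show instead that the corrector in the martingale
decomposition of~\cite{GL} grows at most like a small power of~$R$. Such a
bound at scale~$R$ implies that recollisions after time~$R$ are much rarer
than the tail~$1/R$ suggests, and this gives the bound at a larger scale.
Galilean invariance enters twice. A large boost of the gas shows that no
atom can keep colliding with the rod, and a small boost gives a lower bound
on the fluctuations. For the Einstein relation we work on the time
scale~$F^{-2}$, where~$F$ is the force, as in~\cite{LR,GMP}.

The next section defines the mechanical model and its truncations and states
the results. The truncated processes are studied in Section~\ref{s_trunc},
and the theorems on the rod are deduced in Section~\ref{s_rod}.

\section{Formal definitions and results}
\label{s_results}

\subsection{Rod in an ideal gas}

Let $\phi$ be the standard Gaussian density. The atoms have unit mass and do
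not interact. At time~$0$, their positions $(x_1,x_2)$ and velocities
$(w,u)$ form a Poisson process with intensity
\[
 \eps^{-1}\phi(w)\phi(u)\,dx_1\,dx_2\,dw\,du .
\]
The rod has mass $M>0$, occupies the segment $\{Q_t\}\times[0,\eps]$, and has
velocity~$V_t$. We take $Q_0=0$, and~$V_0$ centered Gaussian with
variance~$1/M$, independent of the gas. Between collisions, $M\dot V=F$.
A collision leaves~$u$ unchanged and transforms $(V,w)$ into
\begin{equation}
\label{rule}
 V'=V+\frac{2}{M+1}(w-V),\qquad w'=w-\frac{2M}{M+1}(w-V).
\end{equation}
We write $\IP,\IE$ for probability and expectation. A rod of length~$l$,
pulled by a force~$f$ through a gas of density~$n$ and temperature~$T$,
reduces to this model by a change of units, with $\eps=nl^2$ and
$F=f/(nl\,k_BT)$.

In a bounded time the rod meets only finitely many atoms; see the comment
after Lemma~\ref{l_coll}. As usual for billiard systems, multiple collisions,
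grazing collisions and accumulations of collisions occur only for a null set
of initial data, by the invariance of the Liouville measure
(cf.~\cite[Chapter~6]{CFS}). So the motion is a.s.\ well defined.

\begin{theo}
\label{t_main}
For any $M>0$ and $F_0>0$ there is $\eps_0>0$ such that, if
$0<\eps\leq\eps_0$ and $|F|\leq F_0$, the following holds with deterministic
$v(F)\in\R$ and $\sigma(F)>0$.
\begin{itemize}
\item[(i)] $Q_t/t\to v(F)$ as $t\to\infty$, $\IP$-a.s.
\item[(ii)] As $T\to\infty$, the process
$\big(T^{-1/2}(Q_{Tt}-v(F)Tt),\,t\geq0\big)$ converges in law to a Brownian
motion with variance $\sigma^2(F)$.
\item[(iii)] The law of~$V_t$ converges in total variation, at a polynomial
rate, to a law with mean~$v(F)$.
\end{itemize}
\end{theo}

\begin{theo}
\label{t_einstein}
Under the same assumptions, $v$ and $\sigma$ are continuous on $[-F_0,F_0]$,
we have $Fv(F)>0$ for $F\neq0$, and
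\[
 \lim_{F\to0}\frac{v(F)}{F}=\frac{\sigma^2(0)}{2}.
\]
\end{theo}

\subsection{Collision process with truncated memory}

An atom that meets the rod has spent some time~$\alpha$ in the strip
$\R\times[0,\eps]$ and will stay there for some time~$\beta$. Let~$\nu$ be
the law of $(\alpha,\beta)=(\eps Y/|u|,\eps(1-Y)/|u|)$, where~$Y$ is uniform
on $[0,1]$ and~$u$ is an independent standard Gaussian. Then
\[
 \nu[\alpha\geq s]=\nu[\beta\geq s]\leq g(s):=\min\{1,\eps/s\}.
\]

A \emph{state}~$z$ consists of the velocity~$V$ of the rod, a \emph{record}
of its path during some time interval ending at the present, and a finite
list of atoms. Each atom has a side (left or right of the rod), a horizontal
position and velocity, an \emph{age} (the time since its first collision),
and a remaining time in the strip. Positions are taken relative to the rod.
We denote by~$o$ the state with $V=0$, no record and no atoms. The
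\emph{inward speed}~$p$ of an atom with velocity~$w$ is~$w^+$ if the atom is
on the left, and~$w^-$ if it is on the right. Put
\[
 Z(z)=M|V|+4\sum_{\text{atoms}}(1+p).
\]

Let~$\NN$ be a Poisson process of points $(t,w,\alpha,\beta,y)$, with
$t,y>0$, of intensity $dt\,\phi(w)dw\,\nu(d\alpha,d\beta)\,dy$. For
$r,L\in[1,\infty]$, the \emph{$(r,L)$-dynamics} $(z_t,t\geq 0)$ is the Markov
process defined by the following rules.
\begin{itemize}
\item The rod and the listed atoms move and collide as above. An atom is
deleted when it leaves the strip or when its age reaches~$r$. Only the
last~$r$ time units of the record are kept.
\item A point of~$\NN$ is a \emph{candidate} if $y<|V_{t-}-w|$. It is
rejected if the line $s\mapsto Q_t-w(t-s)$ meets the recorded path at some
$s\in[t-\alpha,t)$. Otherwise an atom with velocity~$w$ and remaining
time~$\beta$ is added to the list, and collides with the rod at time~$t$.
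\item At a multiple or grazing collision, and at an accumulation time of
collisions, all atoms are deleted. This convention defines the process from
every state. We count such an event as a collision of the atoms involved.
\item As soon as $Z\geq L$, the state is \emph{reset} to~$o$.
\end{itemize}
We write $\PP_z,\EE_z$ for the process started from~$z$, and
$Q_t=\int_0^tV_s\,ds$, $Z_t=Z(z_t)$. The atoms listed in~$z$ are called
\emph{initial}.

The mechanical motion has the law of the $(\infty,\infty)$-dynamics started
with velocity~$V_0$, no record and no atoms; this description goes back
to~\cite{DGL}. Indeed, the initial data whose free path meets the rod by
time~$t$ form a stopping set, and, given the atoms in a stopping set, the
remaining ones are Poisson on its complement~\cite[Appendix~A]{LPY}.
Replacing the coordinate~$x_1$ by the collision time produces the Jacobian
$|V_{t-}-w|$. Hence first collisions have the same conditional intensity as
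accepted candidates.

We call the $(R,\log R)$-dynamics the \emph{process of level~$R$}. The main
estimate says that its mean displacement depends little on the initial state.

\begin{theo}
\label{t_corr}
For any $M,F_0>0$ there are $\delta,R_0,\eps_0>0$ such that, for
$\eps\leq\eps_0$, $|F|\leq F_0$ and $R\geq R_0$, the corrector
\[
 \chi_R(z)=\lim_{t\to\infty}(\EE_zQ_t-\EE_oQ_t)
\]
of the process of level~$R$ exists, and $|\chi_R(z)|\leq R^{1/200}$ whenever
$Z(z)\leq\delta\log R$.
\end{theo}

\section{Proofs for the truncated processes}
\label{s_trunc}

Throughout, $\eps\leq1$ and $|F|\leq F_0$. The positive constants
$c,C,C_1,\ldots,K$ depend only on~$M$ and~$F_0$, and $c,C$ may change from
line to line. We write
\[
 \Lambda=\log R,\qquad I(s,t)=\int_s^t(1+|V_{s'}|)\,ds',\qquad
 \rho=\frac{|M-1|}{M+1}<1 .
\]
In a statement made ``for large~$R$ and small~$\eps$'', the two thresholds
may depend on $M$, $F_0$ and a parameter~$\eta$, but not on each other.

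\begin{lmm}
\label{l_coll}
In a collision with an atom of inward speed~$p$, the inward speed does not
increase, $|V'|\leq\max\{|V|,Cp\}$, and~$Z$ decreases by at least $c|V'-V|$.
\end{lmm}

\noindent\textit{Proof.}
By symmetry, let the atom be on the left, so that $w>V$ and $w'<w$.
By~\eqref{rule},
\[
 V<V'\leq\rho|V|+\frac{2p}{M+1},
\]
which gives the bound on~$|V'|$. If $w'\geq0$, then~$p$ decreases by
$M|V'-V|$, so~$Z$ decreases by at least $3M|V'-V|$. If $w'<0<w$, then
$|V'|\leq\rho|V|+2w/(M+1)$, so~$Z$ decreases by at least
$M(1-\rho)|V|+2w\geq c|V'-V|$. If $w\leq0$, then $V<0$ and $V<V'\leq\rho|V|$,
so $|V|-|V'|\geq\frac12(1-\rho)|V'-V|$.
\qed

In particular, the speed up to time~$t$ is at most $C(Z_0+t+\max|w|)$, the
maximum being over the candidates so far. Among the points of~$\NN$ before
time~$t$ with $y<x+|w|$, the largest~$|w|$ is a.s.\ $o(x)$ as $x\to\infty$.
So the speed is locally bounded and candidates do not accumulate. The same
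argument applies to the mechanical system.

Lemma~\ref{l_coll} also bounds the total variation of the velocity, resets
included:
\begin{equation}
\label{var}
 \mathop{\rm Var}\nolimits_{[0,t]}V\leq
 C\Big(Z_0+t+\sum_{\text{candidates in }(0,t]}(1+|w|)\Big).
\end{equation}
To estimate such sums, let $(A_s)$ be deterministic sets of pairs
$(\alpha,\beta)$, and let $\lambda,x>0$. We have
$\int|V-w|(e^{\lambda(1+|w|)}-1)\phi(w)dw\leq C(\lambda)(1+|V|)$. By the
maximal inequality for the exponential supermartingale, with probability at
least $1-e^{-x}$, for all~$t$,
\begin{equation}
\label{expo}
 \lambda\sum_{\substack{\text{candidates at times }s\leq t\\
 \text{with }(\alpha,\beta)\in A_s}}(1+|w|)
 \leq x+C(\lambda)\int_0^t(1+|V_s|)\,\nu(A_s)\,ds .
\end{equation}

For an integer~$t_0$, the dynamics \emph{cut at~$t_0$} is obtained by
suppressing all candidates $(s,w,\alpha,\beta,y)$ with
$t_0\in[s-\alpha,s+\beta]$. The next two lemmas hold for every $(r,L)$,
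with or without a cut.

\begin{lmm}
\label{l_int}
For every state~$z$, integer $t\geq1$ and $x>0$,
\[
 \PP_z\big[I(0,t)>C_1(Z(z)+t+x)\big]\leq2e^{-x}.
\]
\end{lmm}

\noindent\textit{Proof.}
Divide $[0,t]$ into cells of length~$h$, where $1/h$ is an integer to be
chosen. In a given cell, consider the points of~$\NN$ in its middle third
with $|w|\leq1$ and $\alpha,\beta<h/3$. They are never suppressed. Let~$Y$ be
the smallest of their $y$-coordinates. These variables are i.i.d.\
exponential, with a rate bounded below in terms of~$h$ only.

Let~$m$ be the supremum of~$|V|$ and~$W$ the variation of~$V$ in the cell.
Suppose that $m>4(1+Y+W)$. For the point that realizes~$Y$, the difference
$V-w$ then keeps its sign in the cell, and $|V-w|\geq m/2>Y$. This point is
therefore an accepted candidate, which gives $W\geq cm$. So in all cases
$m\leq C(1+Y+W)$, with~$C$ independent of~$h$.

Sum over the cells and use~\eqref{var} and~\eqref{expo} with $\lambda=1$.
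With probability at least $1-e^{-x}$,
\[
 I(0,t)\leq Ct+Ch\sum Y+Ch\big(Z(z)+t+x+I(0,t)\big).
\]
Fix~$h$ so that $Ch\leq1/2$. It remains to note that $\sum Y\leq C(t+x)$ with
probability at least $1-e^{-x}$.
\qed

Let~$S_t$ be the sum of $1+|w|$ over the candidates whose time~$s$ satisfies
$s\leq t\leq s+\beta$. The non-initial atoms contribute at most $4S_t$
to~$Z_t$.

\begin{lmm}
\label{l_reg}
There is $K\geq1$ with the following property. Let $\eta\in(0,1)$. For
large~$R$ and small~$\eps$, if $Z(z)\leq\Lambda$, then with
$\PP_z$-probability at least $1-R^{-20}$, for all $0\leq s\leq t\leq R^2$,
\begin{align}
 I(s,t)&\leq K(t-s+\Lambda),\label{G1}\\
 S_t&\leq\eta\Lambda,\label{G2}\\
 M|V_t|&\leq\eta\Lambda+KZ(z),\label{G3}
\end{align}
and the term $KZ(z)$ can be omitted if $t\geq\Lambda$ and no initial atom
collides during $[t-\Lambda,t]$.
\end{lmm}

When these bounds hold we call the evolution \emph{regular}. In that case
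\begin{equation}
\label{G4}
 Z_t\leq5\eta\Lambda+(K+1)Z(z)\qquad\text{for }t\leq R^2 .
\end{equation}

\noindent\textit{Proof.}
Let~$\zeta$ be the first time when $Z_t\geq C_2\Lambda$, where~$C_2$ is chosen
below. Apply Lemma~\ref{l_int} with $x=30\Lambda$ between all pairs of
integer times up to $R^2+1$. Outside an event of probability $CR^{-26}$, we
get~\eqref{G1} for $t\leq\zeta\wedge R^2$, with~$K$ depending on~$C_2$. For
such~$t$ and any $b\in[0,R^2]$,
\begin{equation}
\label{intg}
 \int_0^t(1+|V_s|)\,g(|s-b|)\,ds\leq C\sqrt\eps\,\Lambda .
\end{equation}
Indeed, for $|s-b|\leq1$ we use $|V_s|\leq C\Lambda$ and
$\int_0^1g\leq2\sqrt\eps$. The rest is at most
$2\sum_{1\leq2^i\leq R^2}\eps2^{-i}K(2^i+\Lambda)\leq C\eps\Lambda$.

Let $\eta'\in(0,\eta)$ and $h\in(0,1)$. For each multiple $b\leq R^2$ of~$h$,
use~\eqref{expo} with $A_s=\{s+\beta\geq b\}$, $x=30\Lambda$ and
$\lambda=60/\eta'$. For $t\in[b,b+h]$ with $t\leq\zeta\wedge R^2$, this gives
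\[
 \lambda S_t\leq30\Lambda+C\,C(\lambda)(h+\sqrt\eps)\Lambda .
\]
So $S_t\leq\eta'\Lambda$, if~$h$ and~$\eps$ are small in terms of~$\eta'$.
The total probability excluded is less than~$R^{-20}$.

Now let $t\leq\zeta\wedge R^2$. If $t\geq\sqrt\Lambda$, then by~\eqref{G1}
there is $s\in[t-\sqrt\Lambda,t]$ with $|V_s|\leq2K\sqrt\Lambda$. Otherwise
take $s=0$. An atom that collides during $[s,t]$ has inward speed at most
$Z(z)$ if it is initial, and at most $\eta'\Lambda$ if it is not. By
Lemma~\ref{l_coll},
\[
 M|V_t|\leq C\sqrt\Lambda+C_3\eta'\Lambda+C_3Z(z),
\]
where~$C_3$ depends only on~$M$. The last term is absent in the case
described in the statement. For small~$\eta'$ and large~$R$, the first two
terms add up to at most $\eta\Lambda$. Hence $Z_t\leq(C_3+6)\Lambda$ for
$t\leq\zeta\wedge R^2$, and the choice $C_2=C_3+7$ forces $\zeta>R^2$.
Finally, increase~$K$ so that $K\geq C_3$.
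\qed

Next, we show that the truncated processes satisfy a Doeblin condition.

\begin{lmm}
\label{l_doeb}
Let $\eta\in(0,1)$. For large~$R$ and small~$\eps$, and any $r\in[1,R]$, the
$(r,\Lambda)$-dynamics has an invariant law~$\pi$, and for all $z$ and~$t$
\[
 \big\|\PP_z[z_t\in\cdot\,]-\pi\big\|_{TV}\leq3\exp\big(-t/(rR^\eta)\big).
\]
\end{lmm}

\noindent\textit{Proof.}
Because of the resets, we may assume that $Z(z)<\Lambda$. Fix a
small~$\eta'$. We erase the memory of~$z$ in three steps.

First, let $t_0=\lceil r+\Lambda\rceil+1$. Up to time~$t_0$, the law of the
process dominates the law of the process cut at~$t_0$, multiplied by
$\exp(-\int_0^{t_0}(1+|V_s|)g(t_0-s)ds)$. At time~$t_0$ the cut process has no
atoms, and its initial atoms have been absent since time~$r$. By
Lemma~\ref{l_reg} and~\eqref{intg}, with probability at least $R^{-\eta'}$ the
state $z_{t_0}$ has no atoms and satisfies $M|V_{t_0}|\leq\eta'\Lambda$.

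Second, fix $h\leq1/3$ with $F_0h/M\leq1/2$. Consider a unit time interval
that starts with no atoms and with velocity~$V$. Ask that it contain exactly
one candidate, located in its middle third, with $\alpha,\beta<h$,
$|w|\leq3$ and $|w-V_{t-}|\geq1$. This has probability at least $ce^{-C|V|}$.
The candidate is accepted, its atom collides once and leaves, and the final
speed is at most $\rho|V|+C$. After $\lceil C\log\Lambda\rceil$ such intervals
the speed is at most a constant. The probability of this scenario is at
least $R^{-C\eta'}$, and it involves no reset. In one more interval,
choose~$w$ instead so that the final velocity lies in $[C_4,C_4+1]$,
where~$C_4$ is large enough to ensure $w\geq V_{t-}+1$. The final velocity is
affine in~$w$, with slope $2/(M+1)$. So there is a deterministic integer
$t_1\leq r+C\Lambda$ such that the law of~$V_{t_1}$, restricted to the event
that there are no atoms, dominates $R^{-C\eta'}$ times the Lebesgue measure on
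$[C_4,C_4+1]$.

Third, use the process cut at~$t_1$ during $[t_1,t_1+r]$, with the weight
$\exp(-\int_{t_1}^{t_1+r}(1+|V_s|)g(s-t_1)ds)$. This process depends
on~$z_{t_1}$ only through~$V_{t_1}$, and at time $t_1+r$ the older record has
been discarded. By Lemma~\ref{l_reg} and~\eqref{intg}, the expected weight is
at least~$R^{-\eta'}$.

Thus $\PP_z[z_{t_1+r}\in\cdot\,]$ dominates a measure of mass $R^{-C\eta'}$
that does not depend on~$z$. Take $C\eta'\leq\eta/2$ and apply Doeblin's
theorem.
\qed

For the dynamics of Lemma~\ref{l_doeb} we always have $|V|\leq\Lambda/M$. So
$v=\int V\,d\pi$ and $\chi(z)=\lim_t(\EE_zQ_t-\EE_oQ_t)$ exist, and by the
Markov property
\begin{equation}
\label{poisson}
 \chi(z)=\EE_z\big[Q_t-vt+\chi(z_t)\big],\qquad
 \sup|\chi|\leq C\Lambda rR^\eta .
\end{equation}
To improve this bound on~$\chi$ we use Galilean invariance.

Let $z^\theta$ be the state~$z$ seen from a frame moving with
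velocity~$\theta$. Then
\[
 Z(z^\theta)\leq(1+|\theta|)Z(z)+M|\theta| .
\]
Let $\PP^\theta_z$ be the law of the process when $\phi(w)$ is replaced by
$\phi(w-\theta)$ in the intensity of~$\NN$. Every rule except the reset is
Galilean invariant. Hence, for $L=\infty$, the process under $\PP^\theta_z$,
seen from the moving frame, has law $\PP_{z^\theta}$.

Put $f(w)=\phi(w-\theta)/\phi(w)$ and $d\mu=|V_s-w|\phi(w)\,dw\,ds$. For the
candidates up to time~$t$, the density of $\PP^\theta_z$ with respect
to~$\PP_z$ is $\LL(f)=\exp(-\int(f-1)d\mu)\prod f(w)$. We have
\[
 \LL(f)^2=\LL(f^2)\exp\int(f-1)^2d\mu,\qquad \EE_z\LL(f^2)\leq1,
\]
and $\int(f-1)^2d\mu\leq C\theta^2I(0,t)$ for $|\theta|\leq2C_1+3K$. Let the
variable~$X$ and the event $A\subset\{I(0,t)\leq b\}$ be determined by these
candidates. The Cauchy--Schwarz inequality, used as in~\cite{CR}, gives for
every $(r,L)$ and such~$\theta$
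\begin{equation}
\label{boost}
 \big(\EE^\theta_z[X;A]\big)^2\leq e^{C\theta^2b}\,\EE_z[X^2;A].
\end{equation}

From now on, a \emph{unit interval} is an interval $[k,k+1)$ with
integer~$k$.

\begin{lmm}
\label{l_hits}
There is~$C_5$ with the following property. Let $\eta\in(0,1)$. For large~$R$
and small~$\eps$, any $(r,L)$ and any~$z$ with $Z(z)\leq\Lambda$, with
$\PP_z$-probability at least $1-R^{-19}$ no atom collides in more than
$R^\eta e^{C_5Z(z)}$ unit intervals before time~$R^{3/2}$.
\end{lmm}

\noindent\textit{Proof.}
Let $\theta=2C_1+3K$, let~$x$ be a state, and let $m\geq Z(x^\theta)+2$ be an
integer. Suppose first that $L=\infty$. By Lemma~\ref{l_int} in the moving
frame, the event $\{\int_0^m(1+|V_s-\theta|)ds\leq2C_1m\}$ has
$\PP^\theta_x$-probability at least~$1/2$. On this event $Q_m\geq3Km$ and
$I(0,m)\leq Cm$. So~\eqref{boost} with $X=1$ yields
$\PP_x[Q_m\geq3Km]\geq e^{-Cm}$. For general~$L$ it follows that
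\begin{equation}
\label{launch}
 \PP_x[Q_m\geq3Km,\text{ or a reset occurs by time }m]\geq e^{-Cm}.
\end{equation}

Use Lemma~\ref{l_reg} with a small~$\eta'$, and let~$Z^*$ be the right side
of~\eqref{G4}. Take $m=\lceil C(Z^*+1)\rceil$, so that~\eqref{launch} holds
whenever $Z(x)\leq Z^*$. Number the atoms in order of appearance and fix one
of them, say on the right; the other side is symmetric. Let~$\tau_1$ be its
first collision time, and $\tau_{j+1}$ its first collision time in
$[\tau_j+m+\Lambda,\infty)$. Call trial~$j$ a success if the event
in~\eqref{launch} occurs for the process restarted at~$\tau_j$.

The atom stays to the right of the rod, and its velocity is nondecreasing.
So, after a success, at time $\tau_j+m$ it has either been deleted or has
velocity at least~$3K$. By~\eqref{G1}, the mean speed of the rod over any
interval of length at least~$\Lambda$ is at most~$2K$. In a regular evolution,
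a successful trial is therefore the last one before time~$R^{3/2}$.

Let $n=\lceil\Lambda^2e^{Cm}\rceil$. By the strong Markov property, the
probability that the first~$n$ trials all start with $Z\leq Z^*$ and fail is
at most $e^{-\Lambda^2}$. By~\eqref{expo} and~\eqref{G1}, it suffices to take a
union bound over~$R^3$ atoms. Finally,
$n(m+\Lambda+2)\leq R^\eta e^{C_5Z(z)}$ if~$\eta'$ is small.
\qed

We now fix the parameters. Let
\[
 a=\frac1{20},\qquad\gamma=\frac1{200},\qquad\kappa=\frac{a\gamma}4,
 \qquad N=R^{1+2a}.
\]
Choose $\delta>0$, and then $\eta\in(0,\kappa/4]$, so that
\begin{equation}
\label{param}
 2C_5\delta\leq\kappa/4,\qquad(2K+3)\delta\leq1/2,\qquad
 (6K+11)\eta\leq\delta .
\end{equation}
By~\eqref{G4}, a regular evolution that starts in $\{Z\leq6\eta\Lambda\}$
stays in $\{Z\leq\delta\Lambda\}$ up to time~$R^2$. One that starts in
$\{Z\leq2\delta\Lambda\}$ stays in $\{Z\leq\Lambda/2\}$.

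In the next three lemmas, the \emph{reference process} is the
$(r,\Lambda)$-dynamics with $r=1$ or $r=R$, and $v,\chi$ are its speed and
corrector. We assume that, for some $B\in[1,R^\gamma]$,
\begin{equation}
\label{hyp}
 |\chi|\leq B\quad\text{on }\{Z\leq\delta\Lambda\}.
\end{equation}
As before, $R$ is large and~$\eps$ is small. Let
$\bar\chi=(\chi\wedge B)\vee(-B)$. We use two block lengths, $\ell=1$ and
$\ell=\ell_*:=\lceil R^{3\gamma}\rceil$. For the reference process started
from~$x$, put
\[
 D=Q_\ell+\bar\chi(z_\ell)-\EE_x\big[Q_\ell+\bar\chi(z_\ell)\big].
\]
This variable is centered, and $|D|\leq C(B+\ell\Lambda)$. By~\eqref{poisson},
\eqref{hyp} and Lemma~\ref{l_reg},
\begin{equation}
\label{almost}
 \big|\EE_x[Q_\ell+\bar\chi(z_\ell)]-v\ell-\bar\chi(x)\big|\leq R^{-15}
 \qquad\text{if }Z(x)\leq6\eta\Lambda .
\end{equation}

\begin{lmm}
\label{l_low}
If $\ell=\ell_*$ and $Z(x)\leq5\eta\Lambda$, then $\EE_xD^2\geq c\ell$.
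\end{lmm}

\noindent\textit{Proof.}
Let $\theta=\ell^{-1/2}$, $X=Q_\ell-v\ell$ and $A=\{I(0,\ell)\leq3K\ell\}$.
Since $Z(x^\theta)\leq6\eta\Lambda$, \eqref{almost} gives
$|\EE_{x^\theta}X|\leq3B$. Couple $\PP^\theta_x$ and $\PP_{x^\theta}$ by the
change of frame, until one of the two processes is reset. If the evolution
from~$x^\theta$ is regular, then neither is reset by time~$\ell$, the two
values of~$X$ differ by $\theta\ell$, and the first process satisfies~$A$.
Since always $|X|\leq C\ell\Lambda$, we obtain
\[
 \EE^\theta_x[X;A]\geq\sqrt\ell-4B\geq\sqrt\ell/2 .
\]
By~\eqref{boost} with $b=3K\ell$, we have $\EE_xX^2\geq c\ell$. The claim
follows, because $|D-X|\leq3B=o(\sqrt\ell)$.
\qed

We compare the reference process with a \emph{target process}. This is an
$(r',L')$-dynamics with $r'\geq r$ and $L'\geq\Lambda$, started from a
state~$z$ with $Z(z)\leq2\delta\Lambda$. From now on~$Q$ and~$V$ refer to the
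target. Its \emph{reduced state}~$\hat z_t$ retains the velocity, the record
on $[(t-r)^+,t]$, and the non-initial atoms of age less than~$r$.

A time~$t$ is an \emph{inherited defect} if $t=0$, or an initial atom collides
at~$t$, or there is a candidate at~$t$ with $\alpha\geq t$. It is a \emph{new
defect} if a non-initial atom of age at least~$r$ collides at~$t$, or if
there is a candidate at~$t$ with $\alpha\geq r$ whose line meets the path
of the rod at some time in $[0,t-r]$. Let $J(t)$ be the number of unit
intervals that contain a defect of either kind not later than~$t$.

At each time $i\ell$, start a copy of the reference process and run it for
time~$\ell$, using the same points of~$\NN$ as the target. Start it
from~$\hat z_{i\ell}$ if $Z(\hat z_{i\ell})\leq5\eta\Lambda$, and from~$o$
otherwise. Let~$D_i$ be the variable~$D$ of this copy. The~$D_i$ are
martingale differences for the filtration of~$\NN$ at the multiples
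of~$\ell$.

\begin{lmm}
\label{l_comp}
There is an event~$\GG$ of probability at least $1-R^{-18}$ on which the
target is regular and the following holds.
\begin{itemize}
\item[(i)] For both values of~$\ell$ and all $0\leq j<k\leq N/\ell$,
\[
 \Big|Q_{k\ell}-Q_{j\ell}-v(k-j)\ell-\sum_{i=j}^{k-1}D_i\Big|
 \leq C(B+\ell\Lambda)\Lambda\,J(k\ell).
\]
\item[(ii)] Up to time~$N$, each atom collides in at most $R^{\kappa/2}$ unit
intervals, and at most~$R^\kappa$ unit intervals contain an inherited defect.
\item[(iii)] Up to time~$N$, at most $R^{2a+\kappa}$ unit intervals contain a
candidate with $\alpha\geq R$ or a collision of a non-initial atom with
$\beta\geq R$. If $r=R$, these intervals contain all new defects.
\end{itemize}
\end{lmm}

\noindent\textit{Proof.}
Assume that the target is regular. Then it is not reset before time~$N$.
Suppose that there is no defect in $[i\ell-\Lambda,(i+1)\ell]$. By the last
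assertion of Lemma~\ref{l_reg}, $Z(\hat z_{i\ell})\leq5\eta\Lambda$, so the
$i$th copy starts from~$\hat z_{i\ell}$. During the block it accepts the same
candidates and has the same collisions as the target. It is not reset,
because $Z(\hat z_t)\leq Z_t<\Lambda$. So it ends in the state
$\hat z_{(i+1)\ell}$, and by~\eqref{almost}
\[
 D_i=Q_{(i+1)\ell}-Q_{i\ell}-v\ell+\bar\chi(\hat z_{(i+1)\ell})
 -\bar\chi(\hat z_{i\ell})
\]
up to an error~$R^{-15}$. For the other indices~$i$ the same identity holds
up to $C(B+\ell\Lambda)$, and at most $(\Lambda+3)J(k\ell)$ of them are less
than~$k$. Summation gives~(i).

The first claim of~(ii) follows from Lemma~\ref{l_hits} and~\eqref{param}.
Next use~\eqref{expo} with $\lambda=1$ and $x=30\Lambda$. By~\eqref{intg}, at
most $C\Lambda$ candidates at times $t\leq N$ have $\alpha\geq t$.
By~\eqref{G1}, at most $C(\Lambda+N/R)\leq CR^{2a}$ of them have
$\alpha\vee\beta\geq R$. Since there are at most~$\Lambda$ initial atoms,
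(ii) and~(iii) follow.
\qed

The next lemma is the key step. Up to time~$N$ there are of order
$\eps R^{2a}$ atoms that stay in the strip long enough to cause a new defect,
but with high probability none of them does.

\begin{lmm}
\label{l_new}
If $r=R$, the probability of a new defect in $[0,N]$ is at most~$R^{-2a}$.
\end{lmm}

\noindent\textit{Proof.}
Let~$\tau$ be the first new defect. We work on $\GG\cap\{\tau\leq N\}$. Take
$\ell=1$. By Azuma's inequality, outside an event of probability~$R^{-20}$ we
have $|\sum_{i=j}^{k-1}D_i|\leq R^{2\gamma}\sqrt{k-j}$ for all $j<k\leq N$.
Since $J(t)\leq R^\kappa$ for $t<\tau$, Lemma~\ref{l_comp}(i) then gives
\begin{equation}
\label{chord}
 \Big|\frac{Q_t-Q_s}{t-s}-v\Big|\leq\vartheta:=R^{3\gamma-1/2}
 \qquad\text{if }0\leq s\leq t-R/2\text{ and }t\leq\tau .
\end{equation}

Suppose that the defect is a candidate. Its velocity is the slope of a chord
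as in~\eqref{chord}, so $|w-v|\leq\vartheta$. The expected number of
candidates up to time~$N$ with $\alpha\geq R$, $|w-v|\leq\vartheta$ and
$|V_{t-}|\leq\Lambda/M$ is at most $C\Lambda\vartheta N/R=o(R^{-2a})$.

Suppose now that the defect is a collision of an atom that first collided at
time $s_0\leq\tau-R$. Let it be on the right; the other case is symmetric.
Its position~$X_t$ is convex in~$t$, with $X_t\geq Q_t$ and $X_\tau=Q_\tau$.
Put $s_1=s_0+R/2$. During $[s_0,s_1]$ the velocity of the atom is at most
\[
 \frac{X_\tau-X_{s_1}}{\tau-s_1}\leq\frac{Q_\tau-Q_{s_1}}{\tau-s_1}
 \leq v+\vartheta .
\]
By Lemma~\ref{l_comp}(ii), the atom has a collision at some time
$s\leq s_1-2\sqrt R$ and none in $(s,s+2\sqrt R]$. Therefore
\[
 Q_t\leq Q_s+(v+\vartheta)(t-s)\qquad\text{for }s\leq t\leq s+2\sqrt R .
\]
Now take $\ell=\ell_*$. Define~$k$ by $s\in[(k-1)\ell,k\ell)$, and let
$n=\lfloor\sqrt R/\ell\rfloor$ and $A=R^{4\gamma}$. The last display and
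Lemma~\ref{l_comp}(i) imply
\begin{equation}
\label{below}
 \max_{j\leq n}\sum_{i=k}^{k+j-1}D_i
 \leq2\vartheta\sqrt R+C\ell\Lambda^2R^\kappa\leq A .
\end{equation}

We bound the probability of~\eqref{below} when~$k$ is a stopping time. The
sums form a martingale with increments bounded by $A\leq\sqrt n$, and with
conditional variances at least~$1$ by Lemma~\ref{l_low}. Stop it when it
leaves $[-\sqrt n,A]$. The stopped value is centered and lies in
$[-2\sqrt n,2A]$. So it is negative with probability at most $2A/\sqrt n$, and
its second moment is at most $4A\sqrt n$. This second moment bounds the
expected exit time. Hence~\eqref{below} has probability at most
$6A/\sqrt n\leq CR^{11\gamma/2-1/4}$.

The successive indices~$k$ for which $[(k-1)\ell,k\ell)$ contains a collision
of a non-initial atom with $\beta\geq R$ are stopping times. By
Lemma~\ref{l_comp}(iii), our~$k$ is among the first $R^{2a+\kappa}$ of them.
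So the second case has probability at most
$CR^{2a+6\gamma-1/4}=CR^{-0.12}=o(R^{-2a})$.
\qed

\noindent\textit{Proof of Theorem~\ref{t_corr}.}
The corrector exists by Lemma~\ref{l_doeb}. Let the target be the process of
level $R'\in[R,R^{1+a}]$, and let $Z(z)\leq\delta\log R'\leq2\delta\Lambda$.
Put $n=\lfloor N\rfloor$. Since $(1+a)(1+\eta)<1+2a$, Lemma~\ref{l_doeb} at
level~$R'$ gives
\[
 |\chi_{R'}(z)-\EE_zQ_n+\EE_oQ_n|\leq1 .
\]
Take expectations in Lemma~\ref{l_comp}(i) with $\ell=1$, starting from~$z$
and from~$o$. The complement of~$\GG$ is negligible, since the speed of the
target never exceeds~$C\Lambda$. Thus, under~\eqref{hyp},
\begin{equation}
\label{rec}
 |\chi_{R'}(z)|\leq C(B+\Lambda)\Lambda
 \max_{x\in\{z,o\}}\EE_x[J(N);\GG]+2 .
\end{equation}

Suppose that the theorem holds at level~$R$. Take $r=R$, $B=R^\gamma$ and
$R'=R^{1+a}$. By Lemmas~\ref{l_comp} and~\ref{l_new},
\[
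 \EE_x[J(N);\GG]\leq R^\kappa+R^{-2a}R^{2a+\kappa}=2R^\kappa .
\]
So the right side of~\eqref{rec} is at most
$R^{\gamma+2\kappa}\leq(R')^\gamma$, and the theorem holds at
level~$R^{1+a}$.

It remains to treat the levels $R\in[R_0,R_0^{1+a}]$. Here~$R_0$ is fixed so
large that all the estimates of this section hold for $R\geq R_0$; this choice
is uniform in small~$\eps$. Take $r=1$ and $R'=R$. By~\eqref{poisson},
\eqref{hyp} holds with $B=R^{\gamma/2}$. A new defect requires a candidate with
$\alpha\vee\beta\geq1$, and the expected number of these up to time~$N$ is at
most $C\eps N\Lambda$. Decrease~$\eps_0$ so that this is at most $1/N$ for all
$R\leq R_0^{1+a}$. Then $\EE_x[J(N);\GG]\leq R^\kappa+2$, and the right side
of~\eqref{rec} is at most~$R^\gamma$.
\qed

\section{Proofs for the rod}
\label{s_rod}

We take the process of level~$R$ as the reference, with invariant law~$\pi_R$
and speed~$v_R$. By Theorem~\ref{t_corr}, \eqref{hyp} holds with $B=R^\gamma$.
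The target is the mechanical motion. Since
$\IP[M|V_0|>\eta\Lambda]\leq R^{-20}$ for large~$R$, Lemmas~\ref{l_comp}
and~\ref{l_new} apply after conditioning on~$V_0$. All estimates below are
uniform in $|F|\leq F_0$.

\medskip
\noindent\textit{Proof of Theorem~\ref{t_main}.}
Take $\ell=1$ and let $W_n=\sum_{i<n}D_i$; this martingale depends on~$R$. By
Lemma~\ref{l_comp}, with probability at least $1-2R^{-18}$,
\begin{equation}
\label{approx}
 \max_{n\leq N}|Q_n-v_Rn-W_n|\leq CR^{2a+2\gamma}
 \quad\text{and}\quad\sup_{t\leq N}|V_t|\leq C\Lambda .
\end{equation}
Lemma~\ref{l_int} gives $\IE Q_n^4\leq Cn^4$. So the exceptional event is
negligible when we compute the first two moments at times $n\leq N$.

Take expectations in~\eqref{approx} at $n=\lfloor N\rfloor$, for the
levels~$R$ and $R'\in[R,2R]$. We get $|v_R-v_{R'}|\leq CR^{2\gamma-1}$.
Hence~$v_R$ has a limit $v=v(F)$, with $|v_R-v|\leq CR^{2\gamma-1}$,
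and~\eqref{approx} remains true with~$v$ in place of~$v_R$. Note that
$2a+2\gamma<1/8$. With $R=n$, Azuma's inequality shows that the probabilities
of the events $\{\sup_{t\in[n,n+1]}|Q_t-vt|>n^{3/4}\}$ are summable. This
proves~(i), and also
\begin{equation}
\label{mean}
 |\IE Q_n-vn|\leq Cn^{1/8}.
\end{equation}

There is no initial record and there are no initial atoms. So, on~$\GG$, the
reduced state follows the process of level~$R$, driven by the same~$\NN$, up
to the first new defect. By Lemma~\ref{l_new}, the two agree on $[0,N]$ with
probability at least $1-2R^{-2a}$.

Let~$\mu_R$ be the law of~$V$ under~$\pi_R$. By this coupling and
Lemma~\ref{l_doeb}, for $t\in[R^{1+a},N]$ the law of~$V_t$ is within
$3R^{-2a}$ of~$\mu_R$ in total variation. In particular
$\|\mu_R-\mu_{R'}\|_{TV}\leq6R^{-2a}$ for $R'\in[R,2R]$. Since~$\mu_R$ has
mean~$v_R$ and is supported in $[-\Lambda/M,\Lambda/M]$, these laws converge
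together with their first moments. This proves~(iii).

The conditional variance of~$D_i$ is $q(\hat z_i)$, for a function~$q$ with
$0\leq q\leq CR^{2\gamma}$. Put $\sigma_R^2=\int q\,d\pi_R$. The same coupling,
and the decay of covariances given by Lemma~\ref{l_doeb}, yield for
$n\in[R^{1+a},N]$
\begin{equation}
\label{qv}
 \IE\Big|\frac1n\sum_{i<n}q(\hat z_i)-\sigma_R^2\Big|
 \leq CR^{2\gamma}\Big(R^{-2a}+\sqrt{R^{1+\eta}/n}\,\Big)\leq R^{-2\gamma}.
\end{equation}
Let $s_n=n^{-1/2}\|Q_n-vn\|_{L^2}$. By~\eqref{approx} and~\eqref{qv},
$|s_n-\sigma_R|\leq2R^{-\gamma}$ for these~$n$. Comparing again the levels~$R$
and $R'\in[R,2R]$, we see that~$\sigma_R$ has a limit $\sigma=\sigma(F)$, and
\begin{equation}
\label{sn}
 |\sigma_R-\sigma|\leq CR^{-\gamma},\qquad|s_n-\sigma|\leq Cn^{-c}.
\end{equation}

To see that $\sigma>0$, use Lemma~\ref{l_comp}(i) with $\ell=\ell_*$, at the
largest multiple~$n$ of~$\ell_*$ not exceeding~$N$. The error is at most
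$R^{2a+4\gamma}=o(\sqrt n)$, while by Lemma~\ref{l_low} the martingale has
variance at least~$cn$. Hence $\sigma^2\geq c$.

Finally, given~$T$, define~$R$ by $T=R^{1+3a/2}$. For each fixed $t>0$, the
integer $\lfloor Tt\rfloor$ lies in $[R^{1+a},N]$ when~$T$ is large. The
martingales $T^{-1/2}W_{\lfloor Tt\rfloor}$ have jumps bounded by
$CR^\gamma T^{-1/2}\to0$. By~\eqref{qv} and~\eqref{sn}, their predictable
quadratic variations converge in probability to~$\sigma^2t$. These two
properties imply convergence to a Brownian motion with
variance~$\sigma^2$~\cite[Theorem~18.2]{B}. Now~(ii) follows
from~\eqref{approx}.
\qed

The last ingredient is a fluctuation relation of the type
of~\cite{Cr}.

\begin{lmm}
\label{l_rev}
For all $t>0$ and all measurable $f\geq0$,
\[
 \IE f(Q_t)=\IE\big[f(-Q_t)e^{-FQ_t}\big].
\]
\end{lmm}

\noindent\textit{Proof.}
It suffices to consider continuous~$f$ with compact support. Keep only the
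atoms that visit the strip during $[0,t]$ and start with $|x_1|<n$, and make
the horizontal coordinate periodic with period~$2n$. This is a finite system.
The vertical motion is autonomous, and its law is invariant under the
reflection $s\mapsto t-s$ of time. Given the vertical motion, the horizontal
velocities and the positions relative to the rod have a density proportional
to~$e^{-E}$, where~$E$ is the horizontal kinetic energy.

Let~$\Phi$ be the evolution up to time~$t$, followed by the reversal of all
velocities. It is an involution, and it preserves the product of the vertical
law and the horizontal Lebesgue measure. Also $Q_t\circ\Phi=-Q_t$ and
$E\circ\Phi=E+FQ_t$. Changing variables by~$\Phi$ gives the identity for the
finite system.

As $n\to\infty$, the largest initial speed of a retained atom is a.s.\
$o(n)$. So for large~$n$ the rod moves during $[0,t]$ exactly as in the
infinite system, and we conclude by dominated convergence.
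\qed

\noindent\textit{Proof of Theorem~\ref{t_einstein}.}
Fix~$n$ and~$F$. Almost surely, there are finitely many collisions up to
time~$n$, all of them binary, not grazing, and in the interior of the rod,
and no atom touches an end of the rod. So~$Q_n$ is a.s.\ continuous at~$F$ as
a function of the force. Since $\IE Q_n^4\leq Cn^4$, its first two moments are
continuous in~$F$. By~\eqref{mean} and~\eqref{sn}, $v$ and~$\sigma$ are
uniform limits of continuous functions.

By reflection symmetry~$v$ is odd, so let $F>0$. Lemma~\ref{l_rev} gives
$\IP[Q_t\leq-\sqrt t]\leq e^{-F\sqrt t}$. If $v(F)\leq0$, this contradicts
Theorem~\ref{t_main}(ii). Hence $v(F)>0$.

Now take $F_j\downarrow0$ such that $v(F_j)/F_j\to m\in[0,\infty]$. The
estimates in the proof of Theorem~\ref{t_main} are uniform in the force, and
$\sigma(F_j)\to\sigma(0)$. So, for any $t_j\to\infty$, the variable
$t_j^{-1/2}(Q_{t_j}-v(F_j)t_j)$, taken under the force~$F_j$, converges in law
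to a centered Gaussian with variance~$\sigma^2(0)$. On the other hand, by
Lemma~\ref{l_rev}, any limit in law~$X$ of $F_jQ_{t_j}$ satisfies
\begin{equation}
\label{sym}
 \IE f(X)=\IE\big[f(-X)e^{-X}\big]
\end{equation}
for all continuous~$f$ with compact support.

If $m=\infty$, take $t_j=1/(F_jv(F_j))$. Then $t_j\to\infty$ and
$F_j^2t_j\to0$, so $X=1$, which violates~\eqref{sym}. Therefore $m<\infty$.
Take $t_j=F_j^{-2}$. Then~$X$ is Gaussian with mean~$m$ and
variance~$\sigma^2(0)$, and~\eqref{sym} holds only if $m=\sigma^2(0)/2$.
\qed

\end{document}
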